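\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\ext}{\mathrm{Ext}}
\newcommand{\cond}{\mathrm{Cond}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Bo}{\mathbf{Bohr}}
\newcommand{\UT}{\mathrm{UT}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tp}{\mathsf{T}}

\begin{document}
\title{Extractors for Additive Sources Far Below the Union Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
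\maketitle

\begin{abstract}
A random function on $\Z_p$ extracts from all arithmetic progressions (APs) of length $k$ only when $k=\Omega(\log p)$. We show that length $2^{O(\sqrt{\log\log p})}=(\log p)^{o(1)}$ suffices, even to extract $99\%$ of the entropy with polynomially small error. The extractor is an explicit condenser followed by a hash function. At this length it runs in polynomial time, given an advice string of $(\log p)^{o(1)}$ bits that does not depend on the source.

It follows that one can extract from every distribution on $\Z_p$ that is nearly invariant under a single nonzero translation. This covers the additive sources of Bhowmick, Gabizon, L\^e and Zuckerman, without their assumptions of small doubling and linear entropy. It also follows that the first $2^{k^{c\log k}}$ integers can be colored by $\pm1$ so that every $k$-term progression has discrepancy at most $k^{1/2+\de}$, where $c=c(\de)>0$. This answers a question of Erd\H{o}s in the negative.
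\end{abstract}

\section{Introduction}

A deterministic extractor turns one sample from an unknown but structured distribution into nearly fair bits. For most families of sources the benchmark is a random function, and the challenge is to match it explicitly. This paper concerns a basic family for which a random function is very far from the best possible.

\begin{define}
A function $\ext:G\to\zo^m$ is an \emph{$\eps$-extractor} for a family of distributions on $G$ if, for each $X$ in the family, $|\ext(X)-U_m|\le\eps$. Here $U_m$ is uniform on $\zo^m$, and $|\cdot-\cdot|$ is statistical distance.
\end{define}

We identify a finite set with the uniform distribution on it, so a set of size $k$ has entropy $\log k$. Logarithms are to base $2$.

\paragraph{Arithmetic progressions}
A \emph{$k$-AP} in an abelian group is a set $\{a+td:0\le t<k\}$ of $k$ distinct elements. There are fewer than $p^2$ of them in $\Z_p$. By the union bound, a random function extracts a bit from all of them once $k\ge C\log p$. For $k\le\frac12\log p$ it fails, since it is then likely to be constant on some interval of length $k$. On the other hand, van der Waerden's theorem shows that no function works if $k$ is fixed and $p$ is large. So we ask how short a progression can be and still admit extraction.

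Bhowmick, Gabizon, L\^e and Zuckerman \cite{BGLZ} found a first sign that the union bound is not the answer for sources of this kind. Their extractor for lines in $\F_q^n$ needs $q=\Omega(n)$, whereas the union bound asks for $q=\Omega(n\log n)$. We show that for progressions in $\Z_p$ the gap is superpolynomial.

\subsection{Defining invariant sources}

In \cite{BGLZ}, a set $X\subseteq\Z_p$ is an \emph{$(\alpha,\beta,\tau)$-additive source} if $|X+X|\le|X|^{1+\tau}$ and at least $|X|^\beta$ elements $d$ satisfy $|X\cap(X+d)|\ge(1-\alpha)|X|$. We keep only one such $d$, and we drop the doubling condition.

\begin{define}
A distribution $X$ on $\Z_p$ is \emph{$\alpha$-invariant} if $|X-(X+d)|\le\alpha$ in statistical distance for some $d\neq0$.
\end{define}

The extractor does not know $d$. Every $(\alpha,\beta,\tau)$-additive source with $\beta>0$ and at least two elements is $\alpha$-invariant.

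\subsection{Related work}

The main extractor of \cite{BGLZ} over $\Z_p$ is explicit. It requires entropy $\Omega(\log p)$, small $\tau$, and $\alpha<1/\log p$. The same paper gives an explicit extractor for $k$-APs in $\Z_p^n$ when $k$ exceeds roughly $\sqrt{np}$, building on Gabizon and Raz \cite{GR}.

Over $\F_2^n$, work on sumset sources \cite{CL16,CL22,Li23} led to explicit extractors for entropy $O(\log n)$. Recent papers obtain much smaller error at higher entropy \cite{DG,Li26} or over fields of polynomial size \cite{Cha}. All of these need entropy at least logarithmic in the input length. For affine and sumset sources over $\F_2$ this is unavoidable, because every set of density $1/2$ contains an affine subspace of dimension $\log n-O(1)$.

The weaker requirement that no $k$-AP in $\{1,\dots,N\}$ be monochromatic defines the van der Waerden number $W(k)$. Its lower bounds were exponential in $k$ for a long time \cite{Ber,CFS}. Fox and Hunter \cite{FH} proved a superexponential bound for three colors. The best two-color bound we know of is $W(k)>k^{ck}$ \cite{OAI}, which corresponds to $k\approx\log N/\log\log N$. Graham \cite{Gra} conjectured that $W(k)<2^{k^2}$. For colorings that are nearly \emph{balanced} on every $k$-AP, we know only of exponential bounds. Erd\H{o}s asked whether, for each $c>0$, exponentially many integers already force a $k$-AP of discrepancy $ck$ \cite[Problem 176]{Blo}.

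\subsection{Our results}

The union bound gives error $O\big(\sqrt{(2^m+n\log N)/k}\big)$ for $k$-APs in $\Z_N^n$. Our main theorem essentially replaces $\log N$ by a quantity of size $(\log N)^{o(1)}$.

\begin{THM}[Extractors for APs]\label{T:main}
There is an absolute constant $C$ for which the following holds. Let $N\ge4$, $k\ge2$ and $n,m\ge1$, and put $K=2^{C\sqrt{\log\log N}}$. There is an $\eps$-extractor $\ext:\Z_N^n\to\zo^m$ for $k$-APs with
\[
\eps=\sqrt{\frac{K\,(2^m+n\log k)}{k}} .
\]
If $\eps<1$, it is computable in time $\poly(k,\log N)$ from an advice string of at most $nkK\log k$ bits. A random advice string works with probability at least $1-1/k$, and a valid one can be found deterministically in time $2^{\poly(k)}$.
\end{THM}

Every finite abelian group of rank $n$ and exponent $N$ embeds in $\Z_N^n$, so the theorem applies to it too. In $\Z_p$ it reads as follows.

\begin{COR}[Short APs]\label{C:ap}
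For each $\de\in(0,1/3)$ there is $C_\de$ such that, for every prime $p\ge5$ and every $k$ with $\log k\ge C_\de\sqrt{\log\log p}$, there is a $k^{-\de}$-extractor for $k$-APs in $\Z_p$ that outputs $\lfloor(1-3\de)\log k\rfloor$ bits.
\end{COR}

Thus, on inputs of $\ell=\log p$ bits, almost all of the entropy can be extracted from a progression whose entropy is only $O(\sqrt{\log\ell})$.

\begin{COR}[Additive sources]\label{C:add}
For each $\de\in(0,1/4)$ there is $C_\de$ such that, for every prime $p\ge5$ and every $\alpha$ with $1/p\le\alpha\le2^{-C_\de\sqrt{\log\log p}}$, there is a $2\alpha^{\de/2}$-extractor for $\alpha$-invariant sources in $\Z_p$ that outputs $\lfloor(1-4\de)\log(1/\alpha)\rfloor$ bits.
\end{COR}

The output length is nearly optimal, since an AP of length $\lceil1/\alpha\rceil$ is $\alpha$-invariant. Section~\ref{sec:app} applies these corollaries to generalized progressions and Bohr sets.

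\begin{COR}[Discrepancy]\label{C:disc}
For each $\de>0$ there is $c>0$ such that, for all large $k$ and $N=\lfloor2^{k^{c\log k}}\rfloor$, some $f:\{1,\dots,N\}\to\{-1,1\}$ satisfies $\big|\sum_{x\in X}f(x)\big|\le k^{1/2+\de}$ for every $k$-AP $X\subseteq\{1,\dots,N\}$.
\end{COR}

This answers the question of Erd\H{o}s negatively for every $c\in(0,1]$ in his formulation. In particular $W(k)>2^{k^{\Omega(\log k)}}$, so Graham's conjecture fails. The exponent $1/2$ in Theorem~\ref{T:main} cannot be improved; see Remark~\ref{R:opt}.

The main work is the following condenser, which is fully explicit.

\begin{THM}[A condenser with few patterns]\label{T:cond}
There is an absolute constant $C_0$ for which the following holds. Let $N\ge4$, $k\ge2$ and $K_0=2^{C_0\sqrt{\log\log N}}$. There is a map $\cond:\Z_N\to\zo^L$, with $L\le K_0\log k$, computable in time $\poly(\log N,\log k)$, that has two properties.
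\begin{enumerate}
\item[(i)] Let $a,d\in\Z_N$, and let $T\subseteq\{0,\dots,k-1\}$ have size at least $K_0$. If $\cond(a+td)$ is constant for $t\in T$, then so is $a+td$.
\item[(ii)] All the sequences $(\cond(a+td))_{0\le t<k}$, for $a,d\in\Z_N$, lie in a set $\cP$ of size at most $2^{K_0\log k}$. This set can be listed in time $2^{\poly(k,K_0)}$.
\end{enumerate}
\end{THM}

\paragraph{What remains open}
Our extractor is not explicit in the strict sense of \cite{BGLZ}, because it needs advice. At the shortest lengths in Corollary~\ref{C:ap}, the advice has $(\log p)^{o(1)}$ bits and takes time $2^{(\log p)^{o(1)}}$ to find deterministically. We do not know how to remove it, nor whether these lengths are the shortest possible. Theorem~\ref{T:main} also needs $k>n$, so it does not reduce the field size for full lines in $\F_q^n$.

\subsection{Techniques and Proof Overview}

Property (i) says that the condenser is almost injective on every AP. Property (ii) says that, after condensing, far fewer than $N^2$ sources remain. A random hash of the condensed value then extracts. We obtain both properties from one matrix $\Theta$ whose entries are polynomials in a variable $z$.

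\paragraph{Step 1: A matrix whose multiples do not return.}
We find a strictly upper triangular $\Theta$ such that $I+d\Theta$ is close to the identity, modulo integer unitriangular matrices, only when $N$ divides $d$. Both the number of coefficients and the reciprocal of the precision are $(\log N)^{o(1)}$. For comparison, Dirichlet's theorem shows that about $\log N$ bits would be needed in a torus.

The source of this gain is the positivity of sums of squares, as in Behrend's construction \cite{Beh}. Suppose that $f_1,f_2,\dots$ are real polynomials of degree at most $D$ with coefficients of size about $\de$. We choose an integer polynomial $h$ of degree $O(D)$ so that the coefficients of $h\sum f_i^2$ are positive definite forms in the $f_i$, at $\Theta(D)$ successive scales. If all these coefficients are within $\de$ of integers, then the $f_i$ must in fact have size $\de^{\Omega(D)}$.

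Following Rankin \cite{Ran}, we repeat this squaring $j$ times. Literal repeated squaring would create too many parameters for (ii). We use instead the map $g\mapsto h\,gg^\tp$ on unitriangular matrices, whose trace contains the sum of squares we need. This map can be read off a matrix of only twice the size. So $j$ rounds cost $2^{O(j)}$ coefficients, while they raise the precision to the power $2^{j^2}$. We take $j\approx\sqrt{\log\log N}$.

\paragraph{Step 2: Reducing modulo integer matrices.}
The condenser reduces $I+x\Theta$ modulo a lattice of integer matrices and keeps a few leading digits of each coefficient. If its value repeats many times along an AP, then divided differences produce a near-return of a small multiple of $d$, which Step 1 forbids. This gives (i). Along any AP, the matrix is equivalent to a polynomial in $t$ with few coefficients, all in $[0,1)$. Counting the cells of a hyperplane arrangement then gives (ii).

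The link between fractional parts and unitriangular matrices comes from Bergelson and Leibman \cite{BL}. Reducing the coefficients of a polynomial sequence modulo a lattice is a standard device in the theory of nilsequences \cite{GT}. We use no theorems from these works.

\subsection{Organization}
Section~\ref{sec:def} fixes notation. Section~\ref{sec:ext} derives the extractors from the condenser. Section~\ref{sec:cond} builds the condenser from the matrix $\Theta$, and Section~\ref{sec:mat} constructs $\Theta$.

\section{Definitions}\label{sec:def}

\subsection{Polynomial matrices}
Let $X$ be a real polynomial, or a matrix of real polynomials. Its \emph{coefficients} are the coefficients of all its entries, and $\|X\|$ is the sum of their absolute values. Then $\|XY\|\le\|X\|\,\|Y\|$. Transposing, or permuting rows or columns, does not change the norm. We call $X$ \emph{integral} if its coefficients are integers, so an integral $X$ with $\|X\|<1$ is zero. The floor $\lfloor X\rfloor$ is taken coefficient by coefficient, and $\deg X$ is the largest degree in $z$ of an entry.

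We write $\UT_s(\R[z])$ and $\UT_s(\Z[z])$ for the groups of $s\times s$ upper triangular matrices over these rings with ones on the diagonal.

\subsection{Divided differences}
For a function $f$ on a finite nonempty set $S\subset\Z$, with values in a real vector space, put
\[
f[S]=\sum_{t\in S}\frac{f(t)}{\prod_{t'\in S\setminus\{t\}}(t-t')}.
\]
If $|S|\ge2$, then $f[S]=0$ for constant $f$. Also, if $|S|\ge2$, $\ell(t)=a+td$ and $t\in S$, then
\begin{equation}\label{e:leib}
(\ell f)[S]=\ell(t)\,f[S]+d\,f[S\setminus\{t\}].
\end{equation}

\subsection{Hyperplane arrangements}
We use the following standard bound; see \cite[Section 6.1]{Mat}.

\begin{lem}\label{L:arr}
Let $\ell_1,\dots,\ell_W$ be affine functions on $\R^u$. As $\xi$ ranges over $\R^u$, the set $\{i:\ell_i(\xi)\ge0\}$ takes at most $\sum_{i\le u}\binom Wi\le(W+1)^u$ values.
\end{lem}

\section{Extractors for APs in $\Z_N^n$}\label{sec:ext}

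\subsection{From the condenser to an extractor}

\begin{proof}[Proof of Theorem~\ref{T:main}, given Theorem~\ref{T:cond}]
Take $C=2C_0+1$, so that $K\ge2K_0^2$. We may assume $\eps<1$. Then $n$, $K$ and $2^m$ are all less than $k$. By padding, we may also assume $L=\lfloor K_0\log k\rfloor\ge m$.

Apply $\cond$ to each coordinate to get $\Lambda:\Z_N^n\to\zo^{nL}$. Let $\phi:\zo^{nL}\to\zo^m$ return the first $m$ bits of the value of a random polynomial of degree less than $k$ over $\F_{2^{nL}}$. The values of $\phi$ are uniform and $k$-wise independent. The advice is the list of coefficients of this polynomial, and
\[
\ext(x)=\phi(\Lambda(x)).
\]

Fix a $k$-AP. Its elements are distinct, so by (i), applied in each coordinate, $\Lambda$ takes each value fewer than $K_0$ times on it. Let $\cP'$ be the set of sequences $(v_0,\dots,v_{k-1})$ whose $n$ coordinate sequences all lie in $\cP$, and in which each value occurs fewer than $K_0$ times. By (ii), the image of every $k$-AP lies in $\cP'$, and $|\cP'|\le2^{nK_0\log k}$.

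Fix a sequence in $\cP'$ and a set $Y\subseteq\zo^m$. The multiplicities of the values in the sequence have sum $k$, and so their squares have sum at most $kK_0$. By Hoeffding's inequality,
\[
\Pr\Big[\tfrac1k\,|\{t:\phi(v_t)\in Y\}|>\tfrac{|Y|}{2^m}+\eps\Big]\le\exp(-2\eps^2k/K_0).
\]
We have $\eps^2k/K_0\ge2^m+nK_0\log k+\log k$. A union bound over $\cP'$ and the $2^{2^m}$ sets $Y$ therefore leaves failure probability at most $1/k$.

To find the advice deterministically, list $\cP'$ and test every polynomial against it. This takes time $2^{\poly(k)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:ap}]
If $C_\de$ is large, then $K\log k\le k^\de/2$. With $n=1$ and $2^m\le k^{1-3\de}$, we get $\eps^2\le(k^{1-2\de}+k^\de)/(2k)\le k^{-2\de}$.
\end{proof}

\subsection{Application to additive sources, GAPs and Bohr sets}\label{sec:app}

An extractor for a family of sources also works, with the same error, for convex combinations of those sources.

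\begin{proof}[Proof of Corollary~\ref{C:add}]
Put $k=\lceil\alpha^{-(1-\de)}\rceil\le p$, and use the extractor of Corollary~\ref{C:ap}. It outputs at least the stated number of bits, and we discard any extra ones. Let $X$ be $\alpha$-invariant under $d\ne0$. By the triangle inequality, $X+td$ is within distance $t\alpha$ of $X$. So if $t$ is uniform on $\{0,\dots,k-1\}$ and independent of $X$, then $X+td$ is within distance $(k-1)\alpha/2\le\alpha^\de/2$ of $X$. This last distribution is a convex combination of $k$-APs. The total error is at most $k^{-\de}+\alpha^\de/2\le2\alpha^{\de/2}$.
\end{proof}

\paragraph{GAP sources.}
A proper generalized arithmetic progression with a side of length $k$ is a disjoint union of $k$-APs. So Corollary~\ref{C:ap} applies to it, whatever its rank and its other sides.

\paragraph{Bohr sources.}
Let $S\subseteq\Z_p$ have size $r\ge1$, and let $0<\rho\le1$. The set $\Bo(S,\rho)$ consists of those $x$ for which every $\xi x/p$, $\xi\in S$, is at distance less than $\rho$ from an integer. Suppose that $B=\Bo(S,\rho)$ is regular. This includes the condition $|\Bo(S,(1-\kappa)\rho)|\ge(1-100\kappa r)|B|$ for $0\le\kappa\le1/(100r)$.

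As in \cite{BGLZ}, take $\kappa=\alpha/(100r)$. By \cite[Lemma 4.20]{TV}, $|\Bo(S,\kappa\rho)|\ge(\kappa\rho)^rp$. So if $p>(100r/(\alpha\rho))^r$, this set contains some $d\ne0$. Then $B\cap(B+d)\supseteq\Bo(S,(1-\kappa)\rho)+d$. Hence $B$ is $\alpha$-invariant, and Corollary~\ref{C:add} applies.

\subsection{Application to discrepancy}

\begin{proof}[Proof of Corollary~\ref{C:disc}]
Take $c=(\de/C)^2$, so that $K\le k^\de$. Apply Theorem~\ref{T:main} with $n=m=1$, and put $f(x)=(-1)^{\ext(x\bmod N)}$. A $k$-AP in $\{1,\dots,N\}$ reduces to a $k$-AP in $\Z_N$. The sum of $f$ over it has absolute value at most $2\eps k=2\sqrt{kK(2+\log k)}$, which is at most $k^{1/2+\de}$ for large $k$.
\end{proof}

\begin{remark}\label{R:opt}
Let $p\ge2k$ be prime and $f:\Z_p\to\{-1,1\}$. Any two terms of a random $k$-AP form a uniform pair of distinct elements. So the mean square of $\sum_tf(a+td)$ is at least $k-k(k-1)/(p-1)\ge k/2$. Every one-bit extractor for $k$-APs in $\Z_p$ therefore has error at least $1/\sqrt{8k}$.
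\end{remark}

\section{The condenser}\label{sec:cond}

For the rest of the paper, fix $N\ge4$ and put
\[
j=\big\lceil\sqrt{\log\log N}\,\big\rceil,\qquad s=2^{j+1},\qquad D=3\cdot22^j,\qquad b=(D+2)^2 .
\]
Note that $1\le j\le2\sqrt{\log\log N}$ and $N\le2^{2^{j^2}}$. Theorem~\ref{T:cond} rests on the next lemma, which we prove in Section~\ref{sec:mat}.

\begin{lem}\label{L:theta}
There is a strictly upper triangular $s\times s$ matrix $\Theta$ over $\R[z]$, computable in time $\poly(\log N)$, with the following properties.
\begin{itemize}
\item $N\Theta$ is integral, $\Theta^2=0$, $\deg\Theta\le D$, and the $(1,2)$ entry of $\Theta$ is $1/N$.
\item If $d\in\Z$ and $\gamma\in\UT_s(\Z[z])$ satisfy $\|\gamma(I+d\Theta)-I\|\le b^{-2}$, then $N\mid d$.
\end{itemize}
\end{lem}

\subsection{Construction}

For $i\ge1$, let $\cA_i$ be the space of $s\times s$ matrices over $\R[z]$ of degree at most $iD$ whose $(\mu,\nu)$ entry vanishes unless $\nu-\mu\ge i$. Then $\Theta\in\cA_1$, $\cA_i\cA_{i'}\subseteq\cA_{i+i'}$, and $\cA_i=0$ for $i\ge s$. Put
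\[
A=\sum_{i=1}^{s-1}\dim\cA_i\le s^4D,\qquad P=sAb^2k^{s^3}.
\]
For an integer $x$, let $M_0(x)=I$. For $i=1,\dots,s-1$, define
\begin{equation}\label{e:rec}
M_i(x)=-\big\lfloor xM_{i-1}(x)\Theta\big\rfloor,\qquad E_i(x)=M_i(x)+xM_{i-1}(x)\Theta .
\end{equation}
Both matrices lie in $\cA_i$. The first is integral, and the second has coefficients in $[0,1)$. \emph{The value $\cond(x)$ is the list of the integers $\lfloor Pc\rfloor$, where $c$ runs over the $A$ coefficients of $E_1(x),\dots,E_{s-1}(x)$.}

The output has $A\lceil\log P\rceil=2^{O(j)}\log k$ bits. For $0\le x<N$, each step of \eqref{e:rec} adds $\poly(\log N)$ to the bit length of the numbers involved. So the running time is $\poly(\log N,\log k)$.

It is useful to view \eqref{e:rec} in a group. With a new variable $w$, let
\[
\cG=\Big\{I+\sum_{i=1}^{s-1}X_iw^i:X_i\in\cA_i\Big\},
\]
and let $\Gamma$ be the subgroup of integral elements. Call an element of $\cG$ \emph{reduced} if all its $X_i$ have coefficients in $[0,1)$.

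\begin{claim}\label{c:red}
Every coset $\Gamma g$ contains exactly one reduced element. The reduced element of $\Gamma(I+x\Theta w)$ is $I+\sum_iE_i(x)w^i$, and it depends only on $x\bmod N$.
\end{claim}

\begin{proof}
Write $\gamma=I+\sum\gamma_iw^i$ and $g=I+\sum g_iw^i$. The $w^i$ term of $\gamma g$ is $\gamma_i+g_i+\sum_{0<i'<i}\gamma_{i'}g_{i-i'}$. Given $\gamma_1,\dots,\gamma_{i-1}$, exactly one integral $\gamma_i\in\cA_i$ puts its coefficients in $[0,1)$. For $g=I+x\Theta w$ this is the recursion \eqref{e:rec}. Finally, $\Theta^2=0$ gives
\[
I+(x+N)\Theta w=(I+N\Theta w)(I+x\Theta w),
\]
and the first factor lies in $\Gamma$.
\end{proof}

So $\cond$ is well defined on $\Z_N$. Below we represent $a$ and $d$ by integers.

\subsection{Few collisions}

\begin{lem}\label{L:coll}
Let $T\subseteq\{0,\dots,k-1\}$ have size $s$. If $\cond(a+td)$ is constant for $t\in T$, then $a+td\bmod N$ is constant for $t\in T$.
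\end{lem}

\begin{proof}
Write $T=\{t_0<\dots<t_{s-1}\}$ and $\Delta=\prod_{i<i'}(t_{i'}-t_i)\le k^{s^2}$. Regard $M_i(a+td)$ and $E_i(a+td)$ as functions of $t\in T$, and call them $M_i$ and $E_i$. For every nonempty $S\subseteq T$, the matrix $\Delta M_i[S]$ is integral.

By hypothesis, each coefficient of $E_i$ varies by less than $1/P$ on $T$. Divided differences kill constants, and their denominators are nonzero integers. Hence
\begin{equation}\label{e:small}
\text{every coefficient of $E_i[S]$ has absolute value at most $s/P$, if $|S|\ge2$.}
\end{equation}
By \eqref{e:rec} and \eqref{e:leib}, for $i\ge1$, $|S|\ge2$ and $t\in S$,
\begin{equation}\label{e:dd}
E_i[S]=M_i[S]+\big((a+td)\,M_{i-1}[S]+d\,M_{i-1}[S\setminus\{t\}]\big)\Theta .
\end{equation}

\begin{claim}\label{c:van}
$M_i[S]=0$ whenever $|S|\ge i+2$.
\end{claim}
\begin{proof}
This holds for $i=0$, since $M_0$ is constant. If it holds for $i-1$, then \eqref{e:dd} gives $\Delta M_i[S]=\Delta E_i[S]$. The left side is integral. By \eqref{e:small}, the coefficients of the right side have absolute value at most $\Delta s/P<1$. So both sides vanish.
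\end{proof}

Let $S_i=\{t_0,\dots,t_i\}$. Claim~\ref{c:van} and \eqref{e:dd} give
\[
E_i[S_i]=M_i[S_i]+d\,M_{i-1}[S_{i-1}]\,\Theta\qquad(1\le i<s).
\]
Put $\gamma=\sum_{i=0}^{s-1}\Delta^iM_i[S_i]$, which lies in $\UT_s(\Z[z])$. Multiply the last display by $\Delta^i$ and sum over $i$. Since $\cA_{s-1}\Theta=0$, we obtain
\[
\gamma\,(I+\Delta d\,\Theta)=I+\sum_{i=1}^{s-1}\Delta^iE_i[S_i].
\]
By \eqref{e:small}, the sum on the right has norm at most $Ak^{s^3}s/P=b^{-2}$. Lemma~\ref{L:theta} now shows that $N\mid\Delta d$.

The $(1,2)$ entry of $E_1(x)$ is the fractional part of $x/N$. So for $t,t'\in T$, the number $(t-t')d/N$ is within $1/P$ of an integer. It is also an integer multiple of $1/\Delta$, and $P>\Delta$. It is therefore an integer.
\end{proof}

\subsection{Few patterns}

\begin{lem}\label{L:pat}
All the sequences $(\cond(a+td))_{0\le t<k}$ lie in a set $\cP$ with $\log|\cP|\le2^{O(j)}\log k$. This set can be listed in time $2^{\poly(k,2^j)}$.
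\end{lem}

\begin{proof}
Consider the polynomial sequences
\[
g_\xi(t)=I+\sum_{i=1}^{s-1}\sum_{r=0}^{i}X_{i,r}\,t^rw^i,\qquad X_{i,r}\in\cA_i,
\]
in which the list $\xi$ of all coefficients of the $X_{i,r}$ lies in $[0,1)^u$. Here $u\le sA$.

\begin{claim}\label{c:model}
For all $a,d$ there is $\xi$ such that $\Gamma g_\xi(t)=\Gamma\big(I+(a+td)\Theta w\big)$ for every integer $t$.
\end{claim}
\begin{proof}
Run \eqref{e:rec} with $t$ as a formal variable. That is, put $\gamma_0=I$ and $\gamma_i(t)=-\lfloor(a+td)\gamma_{i-1}(t)\Theta\rfloor$, where the floor acts on the coefficients in both $t$ and $z$. Then $\gamma_i$ has degree at most $i$ in $t$. The product $\big(\sum_{i<s}\gamma_i(t)w^i\big)\big(I+(a+td)\Theta w\big)$ has the form $g_\xi(t)$, and its first factor lies in $\Gamma$ when $t$ is an integer.
\end{proof}

Given $\xi$ and $t$, take the reduced element of $\Gamma g_\xi(t)$ and record $\lfloor Pc\rfloor$ for each of its $A$ coefficients $c$. Let $\cP$ be the set of sequences of such records, for $0\le t<k$, as $\xi$ varies. By Claims~\ref{c:red} and~\ref{c:model}, it contains all the required sequences.

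Put $H=sAk^s$. For $0\le t<k$ we have $\|g_\xi(t)-I\|\le H$. The finite geometric series for the inverse gives $\|g_\xi(t)^{-1}-I\|\le H^s$. A reduced element is within norm $A\le H$ of $I$. So the element $\gamma\in\Gamma$ that makes $\gamma g_\xi(t)$ reduced satisfies
\[
\|\gamma-I\|\le(1+H)(1+H^s)-1\le H^{s+2}.
\]
At most $(2H^{s+2}+1)^A$ elements of $\Gamma$ satisfy this bound.

For each such $\gamma$, each $0\le t<k$, each of the $A$ coefficients $c$ of $\gamma g_\xi(t)-I$, and each $v\in\{0,\dots,P\}$, the quantity $c-v/P$ is an affine function of $\xi$. There are
\[
W\le kA(P+1)(2H^{s+2}+1)^A
\]
of these functions. Knowing which of them are nonnegative tells us, for every $t$, which $\gamma$ makes $\gamma g_\xi(t)$ reduced, and also what the record is. By Lemma~\ref{L:arr}, $\log|\cP|\le sA\log(W+1)$. This is $2^{O(j)}\log k$, because $s$, $A$ and $b$ are all $2^{O(j)}$.

To list $\cP$, try every sequence of records together with every choice of the $k$ elements $\gamma$. Each trial asks whether a system of linear inequalities in $\xi$ is feasible.
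\end{proof}

Choose $C_0$ so large that $K_0$ exceeds $s$ and the factors $2^{O(j)}$ above. Then Lemma~\ref{L:coll}, applied to the subsets of $T$ of size $s$, gives part (i) of Theorem~\ref{T:cond}. Lemma~\ref{L:pat} gives part (ii).

\section{A matrix whose multiples do not return}\label{sec:mat}

It remains to prove Lemma~\ref{L:theta}. We first show how one integer polynomial amplifies precision, and then place that polynomial inside a matrix group.

\subsection{Amplifying precision}

\begin{lem}\label{L:hankel}
Let $e\ge1$ and $B\ge(e+2)^2$ be integers, and put $\de=B^{-2}$. There is $h\in\Z[z]$ of degree at most $8e$, computable in time $\poly(e,\log B)$, with the following property. Suppose that finitely many polynomials $f_i\in\R[z]$ of degree at most $e$ satisfy $\sum_i\|f_i\|\le\de$. Suppose also that every coefficient of $h\sum_if_i^2$ is within $\de$ of an integer. Then $\|f_i\|\le B^{-e}$ for all $i$.
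\end{lem}

\begin{proof}
Let $\zeta_r=rB$ for $r=1,\dots,e+1$. For $\sigma\in\Z$, let $\mu_\sigma=\sum_r\zeta_r^\sigma$, and let $[\mu_\sigma]$ be a nearest integer. Define
\[
h(z)=\sum_{\sigma=-2e}^{6e}[\mu_\sigma]\,z^{6e-\sigma}.
\]
Write $F=\sum_if_i^2=\sum_{c=0}^{2e}F_cz^c$, so that $\|F\|\le\de^2$. Put
\[
Q_\sigma=\sum_{c=0}^{2e}\mu_{\sigma+c}F_c=\sum_r\zeta_r^\sigma\sum_if_i(\zeta_r)^2 .
\]
The second expression shows that $0\le Q_{\sigma+1}\le(e+1)B\,Q_\sigma$.

For $-2e\le\sigma\le4e$, the coefficient of $z^{6e-\sigma}$ in $hF$ is $\sum_c[\mu_{\sigma+c}]F_c$. This differs from $Q_\sigma$ by at most $\de^2/2$. Hence $Q_\sigma$ is within $2\de$ of an integer.

\begin{claim}
$Q_\sigma\le2\de$ for $-2e\le\sigma\le4e$.
\end{claim}
\begin{proof}
Since $\zeta_r\ge1$ and $\deg F\le2e$, we have $Q_{-2e}\le(e+1)\|F\|\le2\de$. Suppose that $Q_\sigma\le2\de$ with $\sigma<4e$. Then $Q_{\sigma+1}\le2\de(e+1)B<1-2\de$, because $2\de(e+2)B\le2B^{-1/2}<1$. So the integer within $2\de$ of $Q_{\sigma+1}$ is $0$.
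\end{proof}

Taking $\sigma=4e$ gives $|f_i(\zeta_r)|\le B^{-2e}$ for all $i$ and $r$. Each Lagrange basis polynomial $\prod_{r'\ne r}(z-\zeta_{r'})/(\zeta_r-\zeta_{r'})$ has norm at most $(e+2)^e$. Interpolation now yields
\[
\|f_i\|\le(e+1)(e+2)^eB^{-2e}\le B^{-e}.\qedhere
\]
\end{proof}

\subsection{Doubling the matrix}

Fix a matrix size $q$, and let $J$ be the $q\times q$ permutation matrix that reverses the coordinates. For $g\in\UT_q(\R[z])$, put $g^*=Jg^{-\tp}J$. The map $g\mapsto g^*$ is an automorphism of $\UT_q(\R[z])$ that preserves $\UT_q(\Z[z])$. For $h\in\Z[z]$, define
\[
\Phi_h(g)=U^{-1}\begin{pmatrix}g&0\\0&g^*\end{pmatrix}U\in\UT_{2q}(\R[z]),
\qquad\text{where}\quad U=\begin{pmatrix}I&hJ\\0&I\end{pmatrix}.
\]

\begin{lem}\label{L:double}
Let $g\in\UT_q(\R[z])$ and $\gamma'\in\UT_{2q}(\Z[z])$. Suppose that $Y'=\gamma'\Phi_h(g)$ satisfies $\|Y'-I\|\le\de\le1/2$. Let $Y$ be the top left $q\times q$ block of $Y'$. Then:
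\begin{enumerate}
\item[(a)] $Y=\gamma g$ for some $\gamma\in\UT_q(\Z[z])$, and $\|Y-I\|\le\de$.
\item[(b)] Every coefficient of $h\sum_{\mu<\nu}Y_{\mu\nu}^2$ is within $\de$ of an integer.
\item[(c)] If $Y$ and $Y^{-1}$ have degree at most $e$, and $\deg h\le8e$, then $Y'$ and $Y'^{-1}$ have degree at most $11e$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\gamma'U^{-1}=\left(\begin{smallmatrix}\gamma&Z\\0&\gamma_2\end{smallmatrix}\right)$. All its blocks are integral, and $\gamma,\gamma_2\in\UT_q(\Z[z])$. Then
\[
Y'=\begin{pmatrix}\gamma&Z\\0&\gamma_2\end{pmatrix}\begin{pmatrix}g&hgJ\\0&g^*\end{pmatrix}
=\begin{pmatrix}Y&X\\0&Y_2\end{pmatrix},
\]
where $Y=\gamma g$, $Y_2=\gamma_2g^*$ and $X=hYJ+Z\gamma_2^{-1}Y_2$. This proves (a).

\begin{claim}
$Y_2=Y^*$.
\end{claim}
\begin{proof}
The matrix $Y_2(Y^*)^{-1}=\gamma_2(\gamma^*)^{-1}$ is integral. It also equals $Y_2\cdot JY^\tp J$. Since $\|Y_2-I\|+\|Y-I\|\le\de$, this product is within norm $\de+\de^2<1$ of $I$. So it equals $I$.
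\end{proof}

Put $S=XJY^\tp$. The claim gives $Y_2JY^\tp=J$, and hence
\begin{equation}\label{e:S}
S=h\,YY^\tp+Z\gamma_2^{-1}J .
\end{equation}
The last term is integral. Moreover,
\[
\|S\|\le\|X\|\,(1+\|Y-I\|)\le\|X\|+\|Y-I\|\le\de .
\]
The trace of $hYY^\tp$ is $hq+h\sum_{\mu<\nu}Y_{\mu\nu}^2$, and $hq$ is integral. Taking traces in \eqref{e:S} proves (b).

For (c), note that $\deg(hYY^\tp)\le10e$. By \eqref{e:S}, the coefficients of $S$ in higher degrees are integers. Since $\|S\|<1$, they vanish, and so $\deg S\le10e$. The bounds now follow from
\[
Y'=\begin{pmatrix}Y&SY^{-\tp}J\\0&JY^{-\tp}J\end{pmatrix},\qquad
Y'^{-1}=\begin{pmatrix}Y^{-1}&-Y^{-1}SJ\\0&JY^\tp J\end{pmatrix}.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{L:theta}}

\paragraph{Construction of $\Theta$}
Put
\[
e_l=3\cdot2^j\cdot11^l\quad(0\le l\le j),\qquad B_l=b^{\,2^{j(j-1-l)}}\quad(-1\le l\le j-1).
\]
Then $e_j=D$, $B_{j-1}=b$ and $B_{l-1}=B_l^{2^j}$. For $0\le l<j$ we have $B_l\ge b\ge(e_l+2)^2$. Let $h_l$ be the polynomial that Lemma~\ref{L:hankel} provides for $(e_l,B_l)$. Define
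\[
\Theta_0=\begin{pmatrix}0&1/N\\0&0\end{pmatrix},\qquad
\Theta_{l+1}=\begin{pmatrix}\Theta_l&h_l(\Theta_l+\Theta_l^\tp)J\\0&-J\Theta_l^\tp J\end{pmatrix},\qquad\Theta=\Theta_j ,
\]
where $J$ has the size of $\Theta_l$.

The matrix $\Theta_{l+1}$ equals $U^{-1}\,\mathrm{diag}(\Theta_l,-J\Theta_l^\tp J)\,U$, with $U$ formed from $h_l$. By induction, $\Theta_l$ is strictly upper triangular of size $2^{l+1}$, and $\Theta_l^2=0$. Also $N\Theta_l$ is integral, $\deg\Theta_l\le e_l$, and the $(1,2)$ entry is $1/N$. Since $(I+d\Theta_l)^{-1}=I-d\Theta_l$, we have
\[
I+d\Theta_{l+1}=\Phi_{h_l}(I+d\Theta_l).
\]
Finally, $(j-1)^2\le\log\log N$ gives $2^{j^2}\le4^j\log N$. So each $\log B_l$ is at most $\poly(\log N)$, and $\Theta$ can be computed in time $\poly(\log N)$.

\paragraph{Ruling out a return}
Suppose that $Y_j=\gamma(I+d\Theta)$ satisfies $\|Y_j-I\|\le b^{-2}$. Let $Y_l$ be its top left block of size $2^{l+1}$. By Lemma~\ref{L:double}(a), each $Y_l$ has the form $\gamma_l(I+d\Theta_l)$ with $\gamma_l$ integral and unitriangular, and $\|Y_l-I\|\le b^{-2}$.

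The $(1,2)$ entry of $Y_0$ is $d/N$ plus an integral polynomial. Its norm is less than $1$, so it is a constant. Thus $Y_0$ and $Y_0^{-1}$ have degree at most $e_0$. Applying Lemma~\ref{L:double}(c) repeatedly, we see that $Y_l$ and $Y_l^{-1}$ have degree at most $e_l$ for every $l$.

\begin{claim}
$\|Y_l-I\|\le B_{l-1}^{-2}$ for $l=j,j-1,\dots,0$.
\end{claim}
\begin{proof}
The case $l=j$ is the hypothesis. Suppose that $\|Y_{l+1}-I\|\le B_l^{-2}$. Apply Lemma~\ref{L:double}(a) and (b) with $\de=B_l^{-2}$. They show that the entries of $Y_l$ above the diagonal satisfy the hypotheses of Lemma~\ref{L:hankel}. So each of these entries has norm at most $B_l^{-e_l}\le B_l^{-3\cdot2^j}$. There are fewer than $s^2\le b\le B_l^{2^j}$ of them. Hence $\|Y_l-I\|\le B_l^{-2\cdot2^j}=B_{l-1}^{-2}$.
\end{proof}

For $l=0$, the claim says that the distance from $d/N$ to some integer is at most
\[
B_{-1}^{-2}=b^{-2\cdot2^{j^2}}<2^{-2^{j^2}}\le1/N .
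\]
So $N\mid d$. This proves Lemma~\ref{L:theta}, and with it Theorems~\ref{T:cond} and~\ref{T:main}.\qed

\end{document}
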